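\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\size}{\mathrm{size}}
\newcommand{\B}{\{0,1\}}
\newcommand{\calR}{\mathcal{R}}

\begin{document}

\title{On the formula size of regular languages and symmetric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which regular languages have Boolean formulas of linear size over the full binary basis. They are those for which the local monoids of the stable semigroup satisfy $x^3=x$ and $xyx^2zx=xyzx$, and this condition is decidable. Every other regular language needs size $\Omega(n\sqrt{\log n/\log\log n})$ for infinitely many $n$. We prove the same bound for all but sixteen symmetric functions of $n$ variables. In particular it holds for the threshold function ``at least two'', where it improves Pudl\'ak's $\Omega(n\log\log n)$ bound of 1984. The main step is to restrict a small formula to a combination of a few read-once formulas, which we then control by their degrees over the two-element field.
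\end{abstract}

\maketitle

The Boolean complexity of a regular language is often visible in its syntactic monoid \cite{Straubing,Koucky}. All regular languages have circuits of linear size, so size is informative only in restricted models. For instance, Kouck\'y, Pudl\'ak and Th\'erien \cite{KPT} proved that a regular language with a neutral letter has constant-depth circuits with linearly many wires exactly when its syntactic monoid lies in the pseudovariety $\mathbf{DA}$, that is, when it is definable in two-variable first-order logic.

The model studied in this paper is that of formulas, in which all sixteen binary connectives are allowed and no intermediate result may be used twice. Here even very simple regular languages are poorly understood. The words over $\B$ with at least two $1$'s have formulas of size $O(n\log n)$. A matching lower bound has been known since the 1960s for formulas over $\{\wedge,\vee,\neg\}$ \cite{Krichevskii}, but its proof does not survive the addition of the exclusive or.

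Hodes and Specker \cite{HS} obtained the first superlinear bound in the presence of that connective. They showed that a small formula becomes trivial on a few variables once the others are set to $0$. Pudl\'ak \cite{Pudlak} found the exact range of validity of this theorem, namely $n\log\log n$. It follows that all but sixteen symmetric functions of $n$ variables have formula size $\Omega(n\log\log n)$. Fischer, Meyer and Paterson \cite{FMP} proved $\Omega(n\log n)$ for symmetric functions such as majority, using restrictions that set many variables to $1$; their method gives no superlinear bound for a fixed threshold. We refer to \cite{Wegener} for an account of these results. As far as we know, Pudl\'ak's bound for ``at least two'' has not been improved, and the regular languages of linear formula size have not been identified.

We address both questions. Throughout, logarithms are in base 2 and
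$$\lambda(n)=\sqrt{\frac{\log n}{\log\log n}}.$$
We show that all but sixteen symmetric functions have formula size $\Omega(n\lambda(n))$ (Theorem~\ref{thm:sym}). We then show that the formula size of a regular language is either $O(n)$ or infinitely often $\Omega(n\lambda(n))$, and that two identities tell the cases apart (Theorem~\ref{thm:main}). In the presence of a neutral letter, regularity need not be assumed: the languages of linear formula size are the Boolean combinations of languages accepted by two-state automata, reading from the left or from the right (Section~\ref{sec:neutral}).

Since the Hodes--Specker theorem fails beyond $n\log\log n$, we cannot ask for a restriction on which the formula is trivial. We look instead for a large restriction on which it has low degree away from the origin. It is obtained in two steps. A sunflower argument, in the manner of Erd\H{o}s and Rado \cite{ER}, reduces the formula to a few read-once formulas (Section~\ref{sec:simple}). Each of these either has low degree or is constant or a disjunction, up to negation, on many variables (Section~\ref{sec:sym}).

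The classification of linear size is complete. The lower bound is not known to be tight, and we do not close the gap between $n\lambda(n)$ and $n\log n$.

\section{Formulas and their pieces}

\subsection{Formula size}

Let $\Gamma$ be a finite alphabet. A \emph{formula on $\Gamma^n$} is a finite rooted tree in which every inner vertex has two children and carries a function $\B^2\to\B$, called its \emph{gate}. Each leaf carries either a constant or a pair $(i,\varphi)$, with $1\le i\le n$ and $\varphi\colon\Gamma\to\B$. In the latter case it is a \emph{leaf of position $i$}, and its value on a word is the image under $\varphi$ of the $i$-th letter. The \emph{size} of a formula is its number of leaves.

For $\Gamma=\B$ this is the usual formula size over the full binary basis. For a larger alphabet, reading the letters through a fixed binary encoding changes sizes by a constant factor only. If $L\subseteq A^*$, we let $\size_L(n)$ be the least size of a formula computing the characteristic function of $L\cap A^n$. Fixing the letters at some positions does not increase size.

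A function $f\colon\B^n\to\B$ is \emph{symmetric} if its value depends only on the \emph{weight} of the input, that is, on its number of $1$'s. We then write $f_j$ for its value at weight $j$. We use the following result.

\begin{thm}[Fischer, Meyer and Paterson \cite{FMP}]\label{thm:FMP}
There is a constant $\kappa>0$ such that every symmetric function $f$ of $n$ variables with $f_j\ne f_{j+2}$, where $2\le j\le n-2$, has formula size at least $\kappa\, n\log\min(j,n-j)$.
\end{thm}

The \emph{degree} of a Boolean function is that of its multilinear polynomial over the two-element field. The function is \emph{affine} if its degree is at most $1$.

\begin{fact}\label{fact:ball}
A function of degree at most $d$ on $\B^m$ which vanishes at all weights $\ge m-d$ is zero.
\end{fact}

Indeed, after complementing the variables, the function vanishes at all weights $\le d$. If it were not zero, it would take the value $1$ at the characteristic vector of a monomial of least degree.

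\subsection{Pieces of a formula}\label{sec:pieces}

If $v$ is a vertex of a formula $F$, let $F_v$ be the set of its descendants, $v$ included. A \emph{piece} is a set of the form $F_v$, or $F_v\setminus F_h$ where $h$ is a proper descendant of $v$. We call $v$ its \emph{top} and $h$ its \emph{hole}.

Given an input word, a piece $P$ defines a map $[P]\colon\B\to\B$, which gives the value at the top as a function of a value imposed at the hole. This map is constant if there is no hole. It depends only on the letters at the positions which have a leaf in $P$.

Suppose that $P_1,\dots,P_m$ are pairwise disjoint pieces contained in a piece $P$. We can evaluate $[P]$ after contracting each $P_j$ to a single vertex, which applies $[P_j]$ to the value at the hole of $P_j$ (or to a constant, if there is no hole).

The next lemma is a form of the classical balancing argument for formulas \cite{Brent}.

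\begin{lem}\label{l:balance}
Every piece $P$ with $m\ge2$ leaves contains at most five pairwise disjoint pieces, each with at most $m/2$ leaves, which together contain all the leaves of $P$.
\end{lem}

\begin{proof}
Let $w$ be a lowest vertex of $P$ such that $F_w\cap P$ has more than $m/2$ leaves. Then $w$ is not a leaf. For each child $w'$ of $w$, the set $F_{w'}\cap P$ is empty or is a piece with at most $m/2$ leaves.

The set $P\setminus F_w$ has fewer than $m/2$ leaves. It is empty or a piece, unless $P$ has a hole $h\notin F_w$. In that case let $u$ be the lowest common ancestor of $w$ and $h$. Removing $u$ from $P\setminus F_w$ leaves at most three pieces, with holes $u$, $w$ and $h$.
\end{proof}

Let $F$ have size $N$. We apply Lemma~\ref{l:balance} to $F$, then to the resulting pieces, and so on, until only pieces with one leaf remain. This yields a tree of pieces, which we call the \emph{hierarchy} of $F$. Each of its members has a \emph{depth} between $0$ and $\log N$, and two members of the same depth are equal or disjoint.

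\section{On stable semigroups and two-state automata}\label{sec:algebra}

This section introduces the algebraic condition and shows that it is sufficient for linear size.

\subsection{Two identities}

Let $L\subseteq A^*$. Its \emph{syntactic morphism} $\eta$ identifies two words $x$ and $x'$ when $uxv\in L\Leftrightarrow ux'v\in L$ holds for all $u,v\in A^*$. If $L$ is regular, then $\eta(A^*)$ is finite, so there is $s\ge1$ such that $\eta(A^s)=\eta(A^{2s})$. The set $S=\eta(A^s)$ satisfies $SS=S$ and is called the \emph{stable semigroup} of $L$, see \cite{Straubing}. Its \emph{local monoids} are the monoids $eSe$, where $e\in S$ is idempotent.

We are interested in the identities
\begin{align}
x^3&=x,\label{id1}\\
xyx^2zx&=xyzx.\label{id2}
\end{align}
Note that they are invariant under reversal, up to renaming the variables.

\begin{exa}\label{ex:three}
The local monoids associated with $(ab)^*$ are idempotent and commutative, so they satisfy both identities.

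The language of words with at least two $a$'s, over $\{a,b\}$, violates~\eqref{id1}.

Finally, consider the words over $\{a,b,c,d\}$ in which the last $a$ or $b$ before the first $c$ exists and is an $a$. Here the syntactic monoid is idempotent, so \eqref{id1} holds. But $abaaca$ is in the language and $abca$ is not, so \eqref{id2} fails.
\end{exa}

\subsection{Profiles of paths}

A \emph{two-state automaton} over a finite alphabet $E$ assigns a map $\B\to\B$ to each letter. The \emph{profile} of a word records, for every such automaton, the map obtained by reading the word from left to right and the map obtained by reading it from right to left. For fixed $E$, a profile consists of a bounded number of bits.

By letting each letter act as a constant, as the identity or as negation, we see that the profile of a word determines:
\begin{itemize}
\item which letters occur, and the parity of the number of occurrences of each;
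\item the order of the first occurrences of the letters, and the parity of the number of $b$'s before the first $a$, for all letters $a\ne b$ that occur;
\item the symmetrical information about last occurrences;
\item the profile of the word obtained by erasing a given set of letters.
\end{itemize}

Now let $E$ be the edge set of a finite directed multigraph, so that paths are words over $E$. We allow an empty path at each vertex. Two paths are \emph{coterminal} if they have the same source and the same target, and a \emph{loop} is a path whose source is its target. We write $c(u)$ for the set of edges of a path $u$.

Let $\equiv$ be the least congruence on paths such that $x^3\equiv x$ and $xyx^2zx\equiv xyzx$ whenever $x,y,z$ are loops at the same vertex. Equivalent paths are coterminal.

\begin{prop}\label{p:paths}
Coterminal paths with the same profile are $\equiv$-equivalent.
\end{prop}

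This is a locality statement in the sense of Tilson \cite{Tilson}; Jones and Szendrei \cite{JS} studied such statements for completely regular monoids in general. We give a direct proof, which rests on two lemmas. Their left-right duals hold as well.

\begin{lem}\label{l:extend}
If $uz$ is a path and $c(z)\subseteq c(u)$, then there is a path $z'$ with $c(z')\subseteq c(u)$ and $uzz'\equiv u$.
\end{lem}

\begin{proof}
Suppose first that $z$ is an edge $a$. Write $u=u_1au_2$. Then $x=au_2$ is a loop, and $u=u_1x\equiv u_1x^3=ua(u_2x)$.

The general case follows by induction on the length of $z$. If $z=z_0a$, choose $z_1$ with $uz_0az_1\equiv uz_0$ and $z_0'$ with $uz_0z_0'\equiv u$, and let $z'=z_1z_0'$.
\end{proof}

\begin{lem}\label{l:middle}
Let $y$ and $y'$ be coterminal paths in which each edge occurs with the same parity. If $uyv$ is a path and $c(y)\cup c(y')\subseteq c(u)\subseteq c(v)$, then $uyv\equiv uy'v$.
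\end{lem}

\begin{proof}
Let $p$ be the target of $u$. Let $C$ be the set of edges which lie on some loop at $p$ made of edges of $u$. This set is strongly connected. It contains every edge $a$ of $y$ or $y'$: follow that path up to and including $a$, and continue with the part of $u$ that comes after an occurrence of $a$.

For coterminal paths $w,w'$ within $C$, write $w\sim w'$ if $u'wv'\equiv u'w'v'$ whenever $u'wv'$ is a path and $C\subseteq c(u')\cap c(v')$. This is a congruence on the paths within $C$, and it suffices to prove that $y\sim y'$.

Let $x$ be a loop within $C$, and let $u',v'$ be as above. By Lemma~\ref{l:extend} and its dual, there are loops $z_1,z_2$ such that $u'\equiv u'xz_1$ and $v'\equiv z_2xv'$. Therefore
$$u'x^2v'\equiv u'\,xz_1x^2z_2x\,v'\equiv u'\,xz_1z_2x\,v'\equiv u'v'.$$
So the square of every loop is $\sim$-equivalent to an empty path. It follows that the classes of loops at $p$ form an abelian group in which every square is trivial. As $C$ is strongly connected, it also follows that every path within $C$ is invertible modulo $\sim$.

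For each vertex $q$ of $C$, choose a path $\sigma_q$ from $p$ to $q$ within $C$. To an edge $a$ from $q$ to $q'$ we associate the class $g_a$ of $\sigma_qa\sigma_{q'}^{-1}$. If $w$ is a path from $q$ to $q'$, the class of $\sigma_qw\sigma_{q'}^{-1}$ is the product of the $g_a$ along $w$. This product depends only on the parity of each edge in $w$. Hence $y\sim y'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:paths}]
Let $u$ and $v$ be coterminal with the same profile, and consider the graph with edge set $c(u)=c(v)$. The edges joining distinct strongly connected components occur exactly once in $u$ and in $v$, and in the same order. They cut $u$ and $v$ into coterminal factors, each obtained by erasing all edges outside one component. Corresponding factors have the same profile. We may therefore assume that $c(u)$ is non-empty and strongly connected.

Apply Lemma~\ref{l:extend} to a continuation of $v$ which uses all the edges of $v$. This gives a loop $x$ with $c(x)=c(v)$ and $vx\equiv v$.

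Let $a_1,\dots,a_t$ be the edges in order of first occurrence, and factor both paths at these occurrences:
$$u=a_1u_1\cdots a_tu_t,\qquad v=a_1v_1\cdots a_tv_t.$$
The paths $u_i$ and $v_i$ are coterminal and use only $a_1,\dots,a_i$. Since the profiles of $u$ and $v$ agree, each edge has the same parity in $u_i$ and $v_i$. By Lemma~\ref{l:middle} we may replace the $u_i$ by the $v_i$ in $ux$, one at a time. Thus $ux\equiv vx\equiv v$.

Dually, there is a loop $x'$ with $x'v\equiv x'u\equiv u$. We conclude that
$u\equiv x'v\equiv x'vx\equiv ux\equiv v$.
\end{proof}

\subsection{Formulas of linear size}

\begin{prop}\label{p:upper}
If the local monoids of the stable semigroup of a regular language $L$ satisfy \eqref{id1} and \eqref{id2}, then $\size_L(n)=O(n)$.
\end{prop}

\begin{proof}
Consider the multigraph whose vertices are the idempotents of $S$, with one edge from $e$ to $f$ for each element of $eSf$. The \emph{value} of a path is the product of these elements; the empty path at $e$ has value $e$. By hypothesis, $\equiv$-equivalent paths have the same value. By Proposition~\ref{p:paths}, the value of a path is thus determined by its endpoints and its profile.

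Each $t\in S$ is a product of $|S|+2$ elements of $S$, and two non-empty proper prefixes of this product are equal. Pumping the factor between them yields a factorization $t=t'e_tt''$, with $t',t''\in S$ and $e_t$ idempotent. We fix one such factorization for each $t$.

Cut an input word $w$ of length $n\ge s$ into $m$ blocks of length $s$, with images $t_1,\dots,t_m\in S$, followed by a word $w_0$ of length less than $s$. Let $\pi$ be the path from $e_{t_1}$ whose $j$-th edge, for $j<m$, goes from $e_{t_j}$ to $e_{t_{j+1}}$ and has value $e_{t_j}t''_jt'_{j+1}e_{t_{j+1}}$. Then
$$\eta(w)=t'_1\cdot\mathrm{value}(\pi)\cdot t''_m\cdot\eta(w_0).$$
So membership of $w$ in $L$ is a function of a bounded number of its letters and of the profile of $\pi$.

It remains to compute each bit of the profile in linear size. An edge of $\pi$ acts on the state $q$ of a two-state automaton by $q\mapsto(q\wedge\alpha)\oplus\beta$, where $\alpha$ and $\beta$ depend on $2s$ letters of $w$. This expression uses $q$ only once, so each edge adds a bounded number of leaves.
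\end{proof}

\section{Simple formulas}\label{sec:simple}

We now turn to lower bounds, which rely on the following variant of read-once formulas. Let $W$ be a set of positions. A \emph{simple formula on $W$} is a tree whose leaves are constants and whose inner vertices are binary gates or unary \emph{switches}. There is exactly one switch for each $i\in W$. It applies to the value of its child a map $\B\to\B$ which depends on the letter at position $i$.

An \emph{assignment} is a map from $W$ to the alphabet. To \emph{normalize} a simple formula at an assignment $\alpha$ is to negate the values of some vertices, compensating at their parents, so that every vertex has value $0$ at $\alpha$. This changes the function computed at most by a negation, and affine gates remain affine.

\subsection{Hidden positions}

We say that a position is \emph{hidden at $\alpha$} if, under the assignment $\alpha$, negating the value of its switch does not affect the value at the root. This notion is not altered by normalization.

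Changing several hidden positions at once may well affect the root: think of a conjunction of two variables which are both $0$. However, half of them can always be changed freely.

\begin{lem}\label{l:hidden}
Let $h$ be a simple formula and let $X$ be a set of positions hidden at $\alpha$. There is a set $Y\subseteq X$ with $|Y|\ge|X|/2$, such that $h$ is constant on the assignments which agree with $\alpha$ outside $Y$.
\end{lem}

\begin{proof}
We argue by induction on $h$. The case of a constant is trivial.

Suppose that the root is a switch. Its position is not hidden, so it is not in $X$. If the switch applies a constant map at $\alpha$, we take $Y=X$. Otherwise the positions of $X$ are hidden in the subformula below the root, and the induction hypothesis applies.

Suppose now that the root is a gate, and let $X_1$ and $X_2$ be the parts of $X$ lying in its two subformulas. Call a side \emph{open} if negating its value alone changes the value of the gate at $\alpha$. If side $j$ is open, the positions of $X_j$ are hidden in the corresponding subformula. Induction then gives $Y_j\subseteq X_j$, with $|Y_j|\ge|X_j|/2$, on which that subformula is constant.

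If both sides are open, we take $Y=Y_1\cup Y_2$. If only one side is open, say the first, we take $Y=Y_1\cup X_2$. If neither is open, we take the larger of $X_1$ and $X_2$.
\end{proof}

\subsection{Small formulas restrict to few simple formulas}

Let $R$ be a piece of a formula. A set $W$ of positions is \emph{separated in $R$} if there are pairwise disjoint pieces $G_i\subseteq R$ ($i\in W$) such that $G_i$ contains all the leaves of position $i$ that lie in $R$.

\begin{prop}\label{p:sunflower}
Let $F$ be a formula of size $N$, let $k,M\ge1$ be integers, and let $U_0$ be a set of positions, each of which has between $1$ and $k$ leaves. Suppose that
$$|U_0|\ge(32kM)^k(1+\log N)^{2k}.$$
Then there are a set $W\subseteq U_0$ with $|W|=M$ and at most $k$ pairwise disjoint pieces, such that these pieces contain all the leaves of the positions of $W$, and $W$ is separated in each of them.
\end{prop}

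\begin{proof}
We maintain a set $U\subseteq U_0$ and a set $\calR$ of pairwise disjoint members of the hierarchy of $F$. Every position of $U$ has a leaf in each member of $\calR$ and no leaf elsewhere; in particular $|\calR|\le k$. Initially $U=U_0$ and $\calR=\{F\}$.

For $R\in\calR$ and $i\in U$, let $G_R(i)$ be the deepest member of the hierarchy containing all the leaves of position $i$ in $R$. Whenever a piece $R$ enters $\calR$, including at the start, we shrink $U$ so that all the $G_R(i)$ have the same depth. This divides $|U|$ by at most $1+\log N$.

As long as possible, we repeat the following step. Suppose that for some $R\in\calR$ and some $G$, more than $|U|/(kM)$ positions $i\in U$ satisfy $G_R(i)=G$. We check below that $|U|\ge kM$, so $G$ has at least two leaves. Each of these positions then has leaves in at least two of the (at most five) children of $G$ in the hierarchy. We keep only those positions for which this set of children is the most frequent one, and we replace $R$ in $\calR$ by these children. This divides $|U|$ by at most $32kM$, before the depths are made uniform.

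Each step increases $|\calR|$. So there are at most $k-1$ steps, and at most $2k-1$ pieces ever enter $\calR$. The hypothesis on $|U_0|$ therefore guarantees $|U|\ge kM$ throughout.

When no step applies, each $i\in U$ satisfies $G_R(i)=G_R(j)$ for some $R\in\calR$ for at most $|U|/M$ positions $j\in U$, counting $i$ itself. We can thus pick greedily a set $W$ of $M$ positions such that, for each $R$, the $G_R(i)$ with $i\in W$ are pairwise distinct. Having the same depth, they are pairwise disjoint.
\end{proof}

\begin{cor}\label{c:structure}
Let $n$ be large enough and let $F$ be a formula on $\Gamma^n$ of size at most $n\lambda(n)/30$. There are an integer $r$ with $1\le r\le\lambda(n)$ and a set $W$ of positions with
$$2^{\sqrt{\log n}}\,(4r)^{4r}\le|W|\le n/2,$$
which have the following property. However the letters outside $W$ are fixed, the value of $F$ is a function of the values of $r$ simple formulas on $W$.
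\end{cor}

\begin{proof}
Let $k=\lfloor\lambda(n)/10\rfloor$, $r=2k$ and $M=\lceil2^{\sqrt{\log n}}(4r)^{4r}\rceil$. By adding $n$ leaves whose values are ignored, we may assume that every position has a leaf. The size $N$ is then at most $kn/2$, and at most $n^2$. So at least $n/2$ positions have between $1$ and $k$ leaves.

Since $4r\le\sqrt{\log n}$, we have $\log M\le\sqrt{\log n}+4k\log\log n+1$. Hence
\begin{align*}
\log\bigl((32kM)^k(1+\log N)^{2k}\bigr)&\le4k^2\log\log n+O\bigl(k\sqrt{\log n}\bigr)\\
&\le\bigl(\tfrac1{25}+o(1)\bigr)\log n.
\end{align*}
For large $n$, it follows that $M\le n/2$ and that Proposition~\ref{p:sunflower} applies. It yields a set $W$ and at most $k$ pieces $R$.

Once the letters outside $W$ are fixed, the value of $F$ depends only on the bits $[R](0)$ and $[R](1)$. Each of these bits is computed by a simple formula on $W$: put a constant at the hole of $R$ and contract each $G_i$ to a switch, as in Section~\ref{sec:pieces}. If this gives fewer than $r$ formulas, we repeat one of them.
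\end{proof}

\section{Degrees and symmetric functions}\label{sec:sym}

In this section the alphabet is $\B$. The \emph{restriction} of a function to a set $U$ of positions is obtained by setting all other positions to $0$. We say that the function is \emph{flat on $U$} if this restriction is constant on non-zero inputs. A function which is flat on $U$ is flat on every subset of $U$.

\begin{lem}\label{l:degree}
A simple formula which computes a function of degree $d$ is flat on a set of at least $d/3$ positions.
\end{lem}

\begin{proof}
Over $\B$, the switch of position $i$ is just a gate whose arguments are its child and the variable $x_i$. We regard $x_i$ in turn as a switch above a constant leaf. So we may assume that no switch lies below another.

Let $X$ be the set of positions of a monomial of degree $d$, and let $i\ne j$ be in $X$. We claim that the gate at the lowest common ancestor $v$ of their switches is not affine. Indeed, the function has the form $P+Qg$, where $g$ is the value of $v$ and the polynomials $P,Q$ involve no variable below $v$. If the gate were affine, no monomial of $g$ would contain both $x_i$ and $x_j$, and neither would any monomial of $P+Qg$.

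If at least $2d/3$ positions of $X$ are hidden at the zero assignment, then Lemma~\ref{l:hidden} concludes the proof. Otherwise the set $Y$ of the other positions of $X$ has more than $d/3$ elements. Normalize at the zero assignment and restrict to $Y$. We show by induction that each vertex computes the disjunction of the variables of $Y$ at or below it.

This is clear for switches and for vertices with no such variable. Consider a gate $g$; it satisfies $g(0,0)=0$. If a position of $Y$ lies on its left side, then $g(1,0)=1$, since that position is not hidden. The same holds on the right. This settles the case where only one side meets $Y$. If both sides do, then $g$ is not affine, so $g(1,1)=1$ and $g$ is a disjunction. Thus the formula is flat on $Y$.
\end{proof}

The following statement plays, in our range of sizes, the role of the Hodes--Specker theorem.

\begin{thm}\label{thm:restriction}
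Let $n$ be large enough and let $f\colon\B^n\to\B$ have formula size at most $n\lambda(n)/30$. There is a set $U$ of positions, with $2^{\sqrt{\log n}}\le|U|\le n/2$, such that the restriction of $f$ to $U$ agrees on all non-zero inputs with a polynomial of degree at most $|U|/2$.
\end{thm}

\begin{proof}
Take $r$ and $W$ from Corollary~\ref{c:structure}. The restriction of $f$ to $W$ is a function of simple formulas $h_1,\dots,h_r$, and every restriction of a simple formula is again computed by a simple formula.

Start with $U=W$. Suppose that some $h_j$ is not flat on $U$ and that its restriction to $U$ has degree greater than $|U|/(2r)$. By Lemma~\ref{l:degree}, we can replace $U$ by a subset of size at least $|U|/(6r)$ on which $h_j$ is flat. Flatness passes to subsets, so this happens at most $r$ times. The final set satisfies
$$|U|\ge|W|/(6r)^r\ge2^{\sqrt{\log n}}.$$

On non-zero inputs, the restriction of $f$ to $U$ is a function of those $h_j$ which are not flat on $U$, hence a multilinear polynomial in them. There are at most $r$ of these, and each has degree at most $|U|/(2r)$.
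\end{proof}

\begin{thm}\label{thm:sym}
There is a constant $c>0$ with the following property. For all large $n$, every symmetric function $f$ of $n$ variables such that $f_j\ne f_{j+2}$ for some $1\le j\le n-3$ has formula size at least $c\,n\lambda(n)$.
\end{thm}

\begin{proof}
Call $j$ \emph{irregular} if $f_j\ne f_{j+2}$, and let $w=2^{\sqrt{\log n}}/4$. If some irregular index lies between $w$ and $n-w$, then Theorem~\ref{thm:FMP} gives the bound $\Omega(n\sqrt{\log n})$ and we are done.

Suppose that there is no such index. Complementing all variables preserves formula size and turns an irregular index $j$ into $n-2-j$. We may therefore assume that some $j$ with $1\le j<w$ is irregular, and that no index between $w$ and $n/2$ is. There is then an affine symmetric function $\ell$ (a constant, or parity plus a constant) which agrees with $f$ at all weights between $w$ and $n/2$.

Assume that $f$ has formula size at most $n\lambda(n)/30$, and let $U$ be given by Theorem~\ref{thm:restriction}. On non-zero inputs, the restriction of $f\oplus\ell$ to $U$ agrees with a polynomial $P$ of degree at most $|U|/2$. This polynomial vanishes at all weights $\ge w$, and $|U|\ge4w$. So $P=0$ by Fact~\ref{fact:ball}.

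On the other hand $\ell_j=\ell_{j+2}$, so $f\oplus\ell$ takes the value $1$ at weight $j$ or at weight $j+2$. Both weights lie between $1$ and $|U|$, a contradiction.
\end{proof}

\begin{rem}
The symmetric functions not covered by Theorem~\ref{thm:sym} are determined by $f_0$, $f_1$, $f_2$ and $f_n$, so there are sixteen of them. They are Boolean combinations of the disjunction, the conjunction and the parity of the variables, and they have linear size.
\end{rem}

\section{The dichotomy for regular languages}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $L$ be a regular language. If every local monoid of its stable semigroup satisfies
$$x^3=x\qquad\text{and}\qquad xyx^2zx=xyzx,$$
then $\size_L(n)=O(n)$. Otherwise there is a constant $c>0$ such that $\size_L(n)\ge c\,n\lambda(n)$ for all large $n$ in some infinite arithmetic progression.
\end{thm}

\subsection{How large can the gap in Theorem~\ref{thm:main} be?}

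A binary word has two $1$'s if and only if, for some $t$, it has a $1$ at a position whose $t$-th binary digit is $0$ and a $1$ at a position whose $t$-th binary digit is $1$. This classical observation gives formulas of size $O(n\log n)$ for a language which violates~\eqref{id1}. So $\lambda(n)$ cannot be replaced by a function growing faster than $\log n$.

\begin{conj}\label{conj}
Theorems~\ref{thm:sym} and~\ref{thm:main} hold with $\log n$ in place of $\lambda(n)$.
\end{conj}

The restriction to an arithmetic progression cannot be avoided, since a regular language may contain no word of odd length.

\subsection{Proof of Theorem~\ref{thm:main}}

The upper bound is Proposition~\ref{p:upper}, and a failure of~\eqref{id1} will be handled by Theorem~\ref{thm:sym}. A failure of~\eqref{id2} can occur in an idempotent monoid (Example~\ref{ex:three}), and it calls for an argument which takes the order of the positions into account.

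\subsubsection{Searching between two markers}

Let $\Gamma=\{\circ,a,b,c\}$. A word over $\Gamma$ is \emph{marked} if it has exactly one $b$ and exactly one $c$, in this order.

\begin{prop}\label{p:markers}
Let $n$ be large enough. Let $F$ be a formula on $\Gamma^n$ which accepts a marked word if and only if some $a$ occurs between the $b$ and the $c$. Then $F$ has size greater than $n\lambda(n)/30$.
\end{prop}

\begin{proof}
Assume the contrary and take $r$ and $W$ from Corollary~\ref{c:structure}. We put $\circ$ at all positions outside $W$, so that $F$ is a function of simple formulas $h_1,\dots,h_r$. Following the general strategy of \cite{FMP}, we will fix letters until these formulas become affine. Let $m=r+3$ and $K=2rm^2$, and note that $4K\le(4r)^4$.

\medskip\noindent\emph{First step: narrowing the interval.}\enspace
We maintain a set $U\subseteq W$ and an assignment $\alpha\colon W\to\{\circ,a\}$ which puts $\circ$ at all positions from $\min U$ to $\max U$. Initially $U=W$. A formula $h_j$ is \emph{dead} if it is constant on all the assignments $W\to\Gamma$ that agree with $\alpha$ outside $U$, and \emph{alive} otherwise. For $i\in U$, let $\alpha_i$ be obtained from $\alpha$ by putting $a$ at position $i$.

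Suppose that in some alive $h_j$, at least $|U|/K$ positions of $U$ are hidden at $\alpha$. By Lemma~\ref{l:hidden}, we can shrink $U$ by a factor at most $2K$ so that $h_j$ becomes dead.

Suppose instead that in some alive $h_j$ and for some $i\in U$, at least $|U|/K$ positions of $U\setminus\{i\}$ are hidden at $\alpha_i$. At least half of them lie on the same side of $i$. Lemma~\ref{l:hidden}, applied to these, gives a set $Y$ with $|Y|\ge|U|/(4K)$. We replace $(U,\alpha)$ by $(Y,\alpha_i)$. The new $a$ lies outside the interval spanned by $Y$, and $h_j$ is now dead.

Dead formulas remain dead, so after at most $r$ such operations neither applies. At that point $|U|\ge|W|/(4K)^r\ge2^{\sqrt{\log n}}>m^2$.

\medskip\noindent\emph{Second step: choosing the markers.}\enspace
Pick $m$ elements of $U$ independently and uniformly. The probability that two of them coincide is less than $1/2$. Consider the event that, in some alive formula, one of them is hidden at $\alpha$, or at $\alpha_i$ for a different chosen position $i$. Its probability is at most $rm^2/K=1/2$.

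So there is a set $Z=\{p<i_1<\dots<i_{r+1}<q\}\subseteq U$ such that, in every alive formula,
\begin{equation}\tag{$*$}
\text{no $j\in Z$ is hidden at $\alpha$, or at $\alpha_i$ with $i\in Z\setminus\{j\}$.}
\end{equation}
We call $i_1,\dots,i_{r+1}$ the \emph{inner} positions. To a vector $x$ of bits indexed by the inner positions we associate a marked word. It has $b$ at $p$ and $c$ at $q$, it has $a$ at the inner positions $i$ with $x_i=1$, and it follows $\alpha$ on the rest of $W$. This word is accepted by $F$ exactly when $x\ne0$.

\medskip\noindent\emph{Third step: each $h_j$ is an affine function of $x$.}\enspace
This is clear if $h_j$ is dead. Let $h_j$ be alive, and normalize it at $\alpha$. Say that an inner position $i$ is \emph{active} if its switch has value $1$ at $\alpha_i$. In that case all the ancestors of the switch have value $1$ at $\alpha_i$ as well, because $i$ is not hidden at $\alpha$.

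We prove by induction that the value of each vertex $v$ is affine in $x$, and that it does not depend on $x$ if no active position has its switch at or below $v$. This is immediate for leaves. It is also immediate for the switch of a position which is not inner, since such a switch applies a fixed map.

Let $v$ be the switch of an inner position $i$, and let $\varepsilon=1$ if $i$ is active and $\varepsilon=0$ otherwise. If no position of $Z$ lies strictly below $v$, then its child has value $0$ and $v$ has value $\varepsilon x_i$. Otherwise $(*)$ shows that the switch applies a bijection both for the letter $\circ$ and for the letter $a$. It then adds $\varepsilon x_i$ to the value of its child. In both cases the claim follows.

Let $v$ be a gate $g$. If one of its sides contains no position of $Z$, that side has value $0$ and $v$ applies a fixed map to the other side. Otherwise $(*)$ gives $g(1,0)=g(0,1)=1$, so $g$ is the exclusive or or the disjunction. The former preserves the claim.

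Suppose finally that $g$ is the disjunction. If an active position $i$ lay on one side, that side would have value $1$ at $\alpha_i$. The positions of $Z$ on the other side would then be hidden at $\alpha_i$, contrary to $(*)$. So no active position lies below $v$, and the value of $v$ does not depend on $x$. This completes the induction.

\medskip
We have obtained $r$ affine functions of $r+1$ variables. There is therefore a vector $x\ne0$ at which they all take the same value as at $0$. But then $F$ takes the same value on the two corresponding words, a contradiction.
\end{proof}

\subsubsection{Completing the proof of Theorem~\ref{thm:main}}\label{sec:complete}

Suppose that a local monoid $eSe$ violates \eqref{id1} or \eqref{id2}. Every element $t\in eSe$ is the image of a word $\bar t$ of length $s$. Fix words $u,v\in A^*$. A formula for $L$ at length $|u|+sn+|v|$ yields a formula on $(eSe)^n$, of the same size, which decides whether
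$$u\,\bar t_1\cdots\bar t_n\,v\in L.$$
The answer depends only on the product $t_1\cdots t_n$. Since $\lambda(|u|+sn+|v|)=\Theta(\lambda(n))$, it suffices to choose $u$ and $v$ so that this problem needs size $\Omega(n\lambda(n))$.

Suppose first that $x^3\ne x$ for some $x\in eSe$. Choose $u$ and $v$ such that exactly one of $u\bar xv$ and $u\bar x^3v$ is in $L$, and allow only $t_i\in\{e,x\}$. Reading $e$ as $0$ and $x$ as $1$, we obtain a symmetric function $f$ with $f_1\ne f_3$. Theorem~\ref{thm:sym} gives the bound.

Suppose now that \eqref{id1} holds in $eSe$ and that $xyx^2zx\ne xyzx$ for some $x,y,z\in eSe$. Choose a context $(u_0,v_0)$ which distinguishes these two elements, and let $u=u_0\bar x$ and $v=\bar xv_0$. Interpret the letters $\circ,a,b,c$ as $e,x^2,y,z$ respectively. The element $x^2$ is idempotent and $x\cdot x^2=x^2\cdot x=x$. So for a marked word, the product $x\,t_1\cdots t_n\,x$ equals $xyx^2zx$ if an $a$ occurs between the markers, and $xyzx$ otherwise. After negating the formula if necessary, Proposition~\ref{p:markers} gives the bound. This proves Theorem~\ref{thm:main}.\qed

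\section{Consequences}

\subsection{Decidability}

The stable semigroup can be computed from an automaton, and identities can be checked in a finite monoid. Theorem~\ref{thm:main} thus has the following consequence.

\begin{cor}
It is decidable whether the language accepted by a given finite automaton has formulas of linear size.
\end{cor}

\subsection{Languages with a neutral letter}\label{sec:neutral}

A letter is \emph{neutral} for $L$ if inserting or deleting it never affects membership in $L$. For such languages, we need not assume regularity. Barrington and Straubing \cite{BS} obtained results in the same spirit for bounded-width branching programs, with bounds of order $n\log\log n$.

\begin{thm}
Let $L\subseteq A^*$ be an arbitrary language with a neutral letter. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $\size_L(n)=O(n)$.
\item $\liminf_{n\to\infty}\size_L(n)/(n\lambda(n))=0$.
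\item The syntactic monoid of $L$ satisfies $x^3=x$ and $xyx^2zx=xyzx$.
\item $L$ is a Boolean combination of languages accepted by deterministic two-state automata and of reversals of such languages.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2).

Suppose that (3) fails. The argument of Section~\ref{sec:complete} involves only the elements $1,x,x^2,y,z$ of the syntactic monoid. By padding with the neutral letter, we can represent them by words of a common length. So the argument applies with $e=1$, whether or not the monoid is finite, and it gives the lower bound along an arithmetic progression. Padding also shows that $\size_L$ is non-decreasing, so the bound holds for all large $n$. Thus (2) implies (3).

If (3) holds, we apply Proposition~\ref{p:paths} to the graph with one vertex and edge set $A$. It shows that membership in $L$ depends only on the profile of a word, which gives (4).

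Finally, (4) implies (1) by the last paragraph of the proof of Proposition~\ref{p:upper}.
\end{proof}

\subsection{De Morgan formulas}

A \emph{De Morgan formula} is one in which all gates are conjunctions or disjunctions. Khrapchenko \cite{Khrapchenko} proved that such a formula for the parity of $n$ variables has size at least $n^2$.

\begin{cor}
A regular language has De Morgan formulas of linear size if and only if the local monoids of its stable semigroup satisfy $x^2=x$ and $xyxzx=xyzx$.
\end{cor}

\begin{proof}
Suppose that the size is linear. Then \eqref{id1} and \eqref{id2} hold by Theorem~\ref{thm:main}. If $x^2\ne x$ in a local monoid, the element $x\cdot x^j$ alternates between $x$ and $x^2$ as $j$ grows. The substitution of Section~\ref{sec:complete} then gives linear-size De Morgan formulas for parity, which is impossible. So $x^2=x$ holds, and \eqref{id2} becomes $xyxzx=xyzx$.

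Conversely, suppose that both identities hold, and add the relations $x^2\equiv x$ for loops $x$ to the definition of $\equiv$. The group in the proof of Lemma~\ref{l:middle} is then trivial, so the hypothesis on parities can be dropped. The proof of Proposition~\ref{p:paths} now uses only the set of edges and the orders of their first and last occurrences. This information is computed by two-state automata in which no letter acts as negation. Their transitions have the form $q\mapsto(q\wedge\alpha)\vee\beta$, so the construction of Proposition~\ref{p:upper} yields De Morgan formulas.
\end{proof}

\subsection*{Conclusion}

On regular languages, formulas of linear size can do no more than run a bounded number of two-state automata, in either direction, over locally computed information. Any further task costs a factor of order at least $\sqrt{\log n/\log\log n}$.

The main question left open is Conjecture~\ref{conj}. The square root in our bound has a single source. If each position is read $k$ times, the degree argument needs $k^{O(k)}$ separated positions, and Proposition~\ref{p:sunflower} raises this number to the power $k$. A better bound would follow from a degree argument which tolerates positions that are not separated.

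It would also be interesting to treat gates with more than two arguments. Lemma~\ref{l:degree} does not extend to them: a read-once formula built from the gate $x+y+z+xyz$ has full degree and is not flat on any two positions.

\end{document}
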